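# Detecting an Anomalous Path in Arbitrary Noise: the Sharp Threshold and the Size of the Minimax Risk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of detecting a directed path in a planar lattice box of side $n$, from independent observations with law $F_0$ off the path and law $F_1$ on it. For a Gaussian shift $\mu_n$, Arias-Castro et al. (2008) and Chatterjee and Zeitouni (2018) placed the minimax threshold between the orders $1/(\log n\sqrt{\log\log n})$ and $1/\sqrt{\log n}$. We find the threshold, with its constant, for every pair $(F_0,F_1)$. The pair may depend on $n$, and neither absolute continuity nor any moment condition is assumed. Let $\ell$ be the likelihood ratio and $\rho=\log(n/\max(\ell,1))$. When tests that ignore the geometry are powerless, the minimax risk drops from one to zero as $\int_{\rho\ge1}(\ell-1)^2\rho\log\rho\,dF_0$ crosses $9/8$. Above the threshold we determine the logarithm of the risk up to a factor $n^{o(1)}$. The results hold whether or not the starting point is known.

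*AMS subject classifications:* 62C20, 62G10, 60K37. *Keywords:* minimax detection, hidden path, general noise, unpredictable paths.

## 1. Introduction

### 1.1. General problem

This paper determines when a directed path hidden in a two dimensional lattice can be detected, for arbitrary laws of the observations. Each node carries an independent observation. Either all observations have law $F_0$, or those along one unknown path have law $F_1$.

The problem was introduced by Arias-Castro, Candès, Helgason and Zeitouni [1]. For $F_0=N(0,1)$, $F_1=N(\mu_n,1)$ and a known starting point, they proved that detection is possible if $\mu_n\sqrt{\log n}\to\infty$ and impossible if $\mu_n\log n\sqrt{\log\log n}\to0$. They also treated exponential families, and they asked for the gap to be closed. Chatterjee and Zeitouni [6] showed that $\mu_n\sqrt{\log n}\ge C$ suffices even when the starting point is unknown. We know of no better published bounds. A related problem, with sparse points along a curve, is studied in [2].

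We remove all assumptions on $F_0$ and $F_1$, and close the gap in that generality. The general answer is not obtained by substituting the $\chi^2$ divergence for $\mu_n^2$. The reason is that an observation with likelihood ratio $\ell$ is useful only at length scales between $\ell$ and $n$. Both the constant and the order of the threshold therefore depend on the tail of $\ell$ (see Corollary 1.3).

Our test looks near a chord of the path whose slope is extremal. The principle that a Lipschitz function is nearly affine where its slope is nearly maximal is classical; see [10]. Near that chord we use a multilinear statistic of the kind introduced for polymers by Berger and Lacoin [4], following [8]. Polynomial statistics were first applied to this detection problem in [6].

The lower bound is a truncated second moment argument, a method used for instance in [5]. As in [1, 3, 7], the slope of the random path is resampled at every scale. Here the slope is a martingale across scales, with nearly triangular marginals. For martingales with prescribed self-similar marginals, see [9].

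The triangular density $\varphi(y)=\frac29(2+y)$ on $[-2,1]$ appears in both bounds, and $\int\varphi^2=4/9$. The set of possible slopes is an interval of half-length $1/2$. The ratio of these two numbers gives the constant $9/8$.

### 1.2. Mathematical formulation of the detection problem

Fix $a\ge0$ and let
$$\mathscr V_n^{(a)}=\{(t,y)\in\mathbb Z^2:\ 0\le t<n,\ -an/2\le y\le t+an/2\}.$$
A *path* is a sequence of integers $\pi=(\pi_0,\dots,\pi_{n-1})$ with $|\pi_0|\le an/2$ and increments in $\{0,1\}$. We identify it with the set of nodes $(t,\pi_t)$. The map $(t,y)\mapsto(t,2y-t)$ turns this into the setting of [6]. The starting point is known when $a=0$.

Let $F_0,F_1$ be probability measures on a measurable space, all of which may depend on $n$. We observe independent variables $X_x$, $x\in\mathscr V_n^{(a)}$.

- **Null hypothesis** (law $\mathbb P_0$): every $X_x$ has law $F_0$.
- **Signal hypothesis** (law $\mathbb P_\pi$, for some path $\pi$): $X_x$ has law $F_1$ if $x\in\pi$, and law $F_0$ otherwise.

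The minimax risk is
$$\gamma_n=\inf_{T}\Big[\mathbb P_0(T=1)+\max_\pi\mathbb P_\pi(T=0)\Big],$$
where $T$ ranges over $\{0,1\}$-valued tests. Asymptotically powerful tests exist if and only if $\gamma_n\to0$. All tests are asymptotically powerless if and only if $\gamma_n\to1$.

### 1.3. Main results

Let $\ell=dF_1/dF_0$, with $\ell=\infty$ on an $F_0$-null set carrying the singular part of $F_1$. We call
$$\rho=\log\frac{n}{\ell\vee1}$$
the *type* of an observation. For $r\ge1$ put
$$J_n=\int\frac{(\ell-1)^2}{1+\ell/n}\,dF_0+nF_1(\ell=\infty),\qquad \Lambda_n(r)=\int_{\rho\ge r}(\ell-1)^2\,\rho\log\rho\;dF_0 .\tag{1.1}$$
Let $\underline\Lambda=\lim_{r\to\infty}\liminf_n\Lambda_n(r)$ and $\overline\Lambda=\lim_{r\to\infty}\limsup_n\Lambda_n(r)$.

**Theorem 1.1.** *Fix $a\ge0$ and any sequence of pairs $(F_0,F_1)$.*

*(a) If $\underline\Lambda>9/8$, then $\gamma_n\to0$.*

*(b) If $\overline\Lambda<9/8$, then $\gamma_n\to0$ if and only if $J_n\to\infty$, and $\gamma_n\to1$ if and only if $J_n\to0$.*

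Note that $0\le\Lambda_n(1)-\Lambda_n(r)\le2J_n\,r\log r$. So when $J_n\to0$, the threshold is simply $\Lambda_n(1)=9/8$.

The second result gives the size of the risk. For real $k\ge1$, let $J^{[k]}$ and $\Lambda^{[k]}(r)$ be given by (1.1) with $k$ in place of $n$, also in the definition of $\rho$, and with the pair $(F_0,F_1)$ unchanged. Write $\Lambda^{[k]}=\Lambda^{[k]}(1)$. Both $J^{[k]}$ and $\Lambda^{[k]}$ are continuous and nondecreasing in $k$. Define the *critical length*
$$\xi_n=\min\{k\in[1,n]:\ J^{[k]}+\Lambda^{[k]}\ge9/8\},$$
with $\xi_n=n$ if there is no such $k$.

**Theorem 1.2.** *Fix $a\ge0$. If the total variation distance between $F_0$ and $F_1$ stays bounded away from $1$, then*
$$1+\log(1/\gamma_n)=n^{1+o(1)}/\xi_n .$$

**Corollary 1.3.** *Let $c\in(0,\infty)$. In each of the following cases, $\gamma_n\to1$ if $x_c>1$, and $\gamma_n=\exp(-n^{1-x_c+o(1)})$ if $x_c<1$.*

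1. *$F_0=N(0,1)$, $F_1=N(\mu_n,1)$ and $\mu_n^2\log n\log\log n\to c$. Here $x_c=9/(8c)$.*
2. *$F_0=\mathrm{Bernoulli}(p_n)$, $F_1=\mathrm{Bernoulli}(n^{-\alpha})$ with $0<\alpha<1$, and $p_n^{-1}n^{-2\alpha}\log n\log\log n\to c$. Here $x_c=\alpha+9/(8c)$.*
3. *$F_0$ and $G$ are exponential with means $1$ and $2$, $F_1=(1-\mu_n)F_0+\mu_nG$, and $\mu_n^2(\log n)^2\log\log n\to c$. Here $x_c=\sqrt{9/(2c)}$.*

**Remark 1.4.** The first case sharpens both halves of [6, Theorem 1.1]. The first two cases have asymptotically equal $\chi^2$ divergences but different thresholds. In the third case the $\chi^2$ divergence is infinite on both sides of the threshold.

**Remark 1.5.** Theorem 1.1 makes no claim at the critical value. Both behaviors occur there, as one sees by letting $c$ approach $9/8$ slowly from either side in the first case. Unlike the upper bound of [6], ours is specific to directed paths.

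### 1.4. Notation

- For $r\ge0$, let $\sigma_n^2(r)=\int_{\rho\ge r}(\ell-1)^2dF_0$. Then $\sigma_n^2(r)\le2J_n$.
- Given $\varepsilon\in(0,1/10)$ and a large integer $D_1$, put $D_{i+1}=\lfloor(1+\varepsilon)D_i\rfloor$ and $\lambda_i=\log D_i$. The set $B_i=[D_i,D_{i+1})\cap\mathbb Z$ is the $i$-th *band*.
- Constants $C$ may depend on $a$, on $\varepsilon$, and on a bound for $J_n$ when one is assumed. Constants implicit in $O(\varepsilon)$ are absolute.

All asymptotic statements apply equally along subsequences. We use the standard fact that a sum of independent uniform variables with total variance $s^2$ has density at most $1/s$, by log-concavity.

## 2. Proof of Theorems 1.1 and 1.2

### 2.1. Upper bound for the detection threshold

We first settle the role of $J_n$. We then build a test adapted to a single scale, and show that every path is caught at some scale.

#### 2.1.1. A linear statistic

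**Lemma 2.1.** *If $J_n\to\infty$ then $\gamma_n\to0$. If $\gamma_n\to1$ then $J_n\to0$.*

*Proof.* Let $g=(\ell-1)/(1+\ell/n)$, with $g=n$ where $\ell=\infty$. This is the density of $F_1-F_0$ with respect to $F_0+F_1/n$, so
$$\int g\,d(F_1-F_0)=\int g^2\,d(F_0+F_1/n)=J_n.\tag{2.1}$$
The law of $\sum_xg(X_x)$ under $\mathbb P_\pi$ does not depend on $\pi$. Its mean exceeds the null mean by $nJ_n$, and both variances are at most $Cn^2J_n$. Chebyshev's inequality gives the first claim.

Let $\Delta$ be the total variation distance between the two laws of the sum. The Cauchy–Schwarz inequality gives $(nJ_n)^2\le2\Delta(Cn^2J_n+n^2J_n^2)$. Since $\gamma_n\le1-\Delta$, the second claim follows. ∎

By passing to subsequences, we may assume in the rest of §2.1 that $J_n$ is bounded.

#### 2.1.2. A test for a single scale

For a large integer $r$, set
$$\lambda=\log r,\qquad u_0=\lceil\lambda^2\rceil,\qquad u_1=\lfloor r/\lambda\rfloor,\qquad\sigma=\sigma_n(r+2u_1),$$
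$$m=\min\{1,\tfrac49(1-\varepsilon)\sigma^2\lambda\},\qquad L=\lceil ne^{-r-u_0}\rceil,\qquad w=8mu_0L .$$
Call $r$ *active* if $m\ge r^{-2}$. In that case $\sigma>0$, and so $ne^{-r-2u_1}\ge1$. The next proposition is proved in §3.1.

**Proposition 2.2.** *Let $r$ be active, $v\in[0,2]$ and $y_0\in\mathbb R$. Let $I$ be a set of $L$ consecutive times, and let $\mathcal R$ be the set of nodes $(t,y)$ with $t\in I$ and $|y-vt-y_0|\le2w$. There is an event, determined by the observations in $\mathcal R$, with the following properties.*

*(i) It has probability $o(1)$ under $\mathbb P_0$.*

*(ii) It has probability $1-o(1)$ under $\mathbb P_\pi$ if $\pi$ stays in $\mathcal R$ during $I$ and $f(t)=\pi_t-vt$ satisfies*
$$f(t+h)-f(t)\le muh\qquad\text{whenever }h\ge ne^{-r-u},\ u\in\{0,\dots,u_1\}.\tag{2.2}$$

*The terms $o(1)$ tend to zero as $r\to\infty$, uniformly in $n$, $\mathcal R$ and $\pi$.*

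When this event occurs, we say that $\mathcal R$ *fires*. Let $v^+(x)$ and $v^-(x)$ be the largest and the smallest slope $(\pi_{t+h}-\pi_t)/h$ among chords of length $h\ge ne^{-x}$.

**Proposition 2.3.** *For every sufficiently large active $r$, there is a test whose type I error is at most $e^{-r}$, and whose type II error is at most $e^{-r}$ for each path satisfying*
$$v^+(r+u)\le v^+(r)+mu,\qquad u=0,\dots,u_1.\tag{2.3}$$

*Proof.* A *corridor* consists of a slope $v\in m\mathbb Z\cap[0,2]$, of $N\ge r^2$ consecutive intervals $I_i=[iL,(i+1)L)$, and of integers $z_i$ with $|z_i|\le Cn/w$ and $\sum|z_{i+1}-z_i|\le2N$. It determines $N$ disjoint regions as in Proposition 2.2, with $y_0=z_iw$. We reject if, in some corridor, at least $N/4$ of the regions fire.

For given $N$ there are at most $Cr^4e^{2r+2u_0}\,2^N\binom{3N}{N}\le e^{3r}16^N$ corridors. Let $p=o(1)$ bound the null probability of firing. The type I error is at most
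$$e^{3r}\sum_{N\ge r^2}(32p^{1/4})^N\le e^{-r}.$$

Now let $\pi$ satisfy (2.3). Take $v=m\lceil v^+(r)/m\rceil$, so that (2.2) holds. A chord attaining $v^+(r)$ contains $N\ge e^{u_0}/2-2$ of the closed intervals $[iL,(i+1)L]$. Each increment of $f$ over one of these intervals is at most $mu_0L$. The increments add up to at least $-m(N+2)L-4L\ge-2mNL$. Hence their absolute values add up to at most $3mu_0NL$. It follows that $z_i=\lfloor f(iL)/w\rfloor$ defines a corridor, and that at least $N/2$ of the increments are at least $-6mu_0L$.

For $s<t$ in $[iL,(i+1)L]$ we have $f(t)-f(s)\le2mu_0L$. This follows from (2.2) if $t-s\ge ne^{-r-2u_0}$, and from $f(t)-f(s)\le t-s\le mL$ otherwise. Thus $|f(t)-f(iL)|\le w$ throughout each of the $N/2$ intervals just found, and $\pi$ stays in the corresponding regions. These regions fire independently, each with probability at least $3/4$. By Hoeffding's inequality the type II error is at most $e^{-N/16}\le e^{-r}$. ∎

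#### 2.1.3. Proof of Theorem 1.1(a)

Put $\bar m_i=\min\{1,\frac49(1-\varepsilon)\sigma_n^2(D_{i+1})\lambda_i\}$, and replace $\bar m_i$ by $0$ if it is smaller than $D_i^{-2}$. If $r'$ is large enough in terms of $\varepsilon$ and $D_1$, then
$$\sum_i\sigma_n^2(D_{i+1})\lambda_i|B_i|=\int(\ell-1)^2\sum_{i:\,D_{i+1}\le\rho}\lambda_i|B_i|\;dF_0\ge(1-2\varepsilon)\Lambda_n(r').$$
Also $\sum_i|B_i|D_i^{-2}\le C/D_1$. Since $\underline\Lambda>9/8$, we can fix $\varepsilon$ so that, for every large $D_1$ and all sufficiently large $n$,
$$\sum_i\bar m_i|B_i|>(1+\varepsilon)/2 .$$

Fix a path. The functions $v^+$ and $-v^-$ are nondecreasing, and their sum lies in $[0,1]$. So there is an $i$ with $\bar m_i>0$ such that one of them increases by at most $\bar m_i|B_i|/(1+\varepsilon)$ on $[D_i,D_{i+1}]$. After the reflection $y\mapsto t-y$ if necessary, this function is $v^+$.

Let $r$ maximize $v^+(r)-\bar m_ir$ over the integers in $[D_i,D_{i+1}]$. Comparison with the value at $D_i$ gives $r-D_i\le|B_i|/(1+\varepsilon)$. Hence $r+2u_1\le D_{i+1}$ when $D_1$ is large. The parameter $m$ attached to $r$ is then at least $\bar m_i$. Therefore $r$ is active, and (2.3) holds by maximality.

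Run the tests of Proposition 2.3 and their reflections for all active $r\ge D_1$, and reject if any of them rejects. The risk is at most $5e^{-D_1}$ for large $n$. Since $D_1$ is arbitrarily large, $\gamma_n\to0$. ∎

### 2.2. Lower bound for the detection threshold

For a prior on paths, let $\mathcal L$ be the prior mean of $\prod_{x\in\pi}\ell(X_x)$. Every test, even a randomized one, has risk at least $\mathbb E_0(1\wedge\mathcal L)$.

**Proposition 2.4.** *Suppose that $\overline\Lambda<9/8$ and that $J_n$ is bounded. For each $\delta\in(0,1)$ there is an $r$ with the following property. For all large $n$, there are a prior on paths with $\pi_0=0$ and a random variable $0\le Z\le\mathcal L$ such that*
$$\mathbb E_0Z\ge(1-\delta)(1-8e^rJ_n/n)^n,\qquad\mathbb E_0Z^2\le1+\delta .$$

*Proof of Theorem 1.1(b).* If $J_n\to0$, then $\mathbb E_0(Z-1)^2\le5\delta$ for large $n$, and so $\gamma_n\ge1-\sqrt{5\delta}$. If $J_n$ is bounded along a subsequence, then $\mathbb E_0Z$ is bounded away from zero along it. So is $\gamma_n$, because
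$$(\mathbb E_0Z)^2\le\mathbb E_0(1\wedge Z)\;\mathbb E_0(Z+Z^2).$$
Lemma 2.1 gives the other two implications. ∎

The rest of §2.2 proves Proposition 2.4.

#### 2.2.1. A martingale with triangular spread

The following lemma is proved in §3.2. Its weights $c_{s,t}$ play the role of density bounds for $M_t$ given the past at time $s$.

**Lemma 2.5.** *For each $N\ge3$ there is a martingale $(M_t)_{0\le t\le N}$ in a filtration $(\mathcal F_t)$ generated by independent innovations. It comes with adapted "ages" $\tau_t\in\{0,\dots,t\}$ and with $\mathcal F_t$-measurable weights $c_{s,t}>0$, for $s<t$, such that:*

*(a) $-3t\le M_t\le(1+3\varepsilon)t$;*

*(b) $\mathbb E[\phi(M_t)/c_{s,t}\mid\mathcal F_s]\le\int\phi$ for every measurable $\phi\ge0$;*

*(c) for every $\psi:\{0,\dots,N\}\to[0,1]$,*
$$\mathbb E\Big[\sum_{s<t\le N}c_{s,t}\,\psi(\tau_t)\,\Big|\,\mathcal F_s\Big]\le\frac49(1+\varepsilon)\sum_{\tau_s<x\le N}\frac{\psi(x)}x+C\sqrt{\log N}.$$

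#### 2.2.2. The prior

Fix $\Lambda\in(\overline\Lambda,9/8)$, then a small $\varepsilon$, and then a large $D_1$. Put $r=D_1^2$, and take $n$ so large that $\Lambda_n(r)\le\Lambda$ and $n\ge2e^r$. In the lower bound, $o(1)$ refers to $D_1\to\infty$ and is uniform in such $n$.

Let $\kappa$ be the image under $\rho$ of the measure $(1+\varepsilon)(\ell-1)^2\mathbf 1_{\rho\ge r}\,F_0$. Let $\vartheta(x)=1$ for $x\le1+\varepsilon$, and $\vartheta(x)=\varepsilon x^{-2}$ otherwise. Define
$$s_i=(1+\varepsilon)^2\!\int\vartheta(D_i/\rho)\,\kappa(d\rho)+\frac1{D_i\lambda_i^3},\qquad m_i=\frac49(1+\varepsilon)^4s_i\lambda_i,\qquad\beta_i=m_i|B_i|.\tag{2.4}$$
For $\rho\ge r$, the sum $\sum_i\vartheta(D_i/\rho)\lambda_i|B_i|$ is at most $(1+O(\varepsilon))\rho\log\rho$, and each of its terms is $O(\varepsilon)\rho\log\rho$. Moreover $\sum_{l\ge i}\lambda_l^{-2}\le C/\lambda_i$. Therefore
$$\sum_i\beta_i\le\frac49\Lambda+O(\varepsilon),\qquad\max_i\beta_i=O(\varepsilon),\qquad\beta_i\ge\frac1{C\lambda_i^{2}}.\tag{2.5}$$
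Put $\alpha_j=\varepsilon m_i$ for $j\in B_i$. For $i<i'$ we have $C^{-1}(D_i/D_{i'})^2s_i\le s_{i'}\le s_i$. Together with the last term in the definition of $s_i$, this gives
$$\alpha_j/\alpha_{j'}\le C(1+|j-j'|)^2,\qquad\alpha_j\ge j^{-2},\qquad\beta_{i+1}\le C\beta_i.\tag{2.6}$$
Finally, let $b_i=\lceil10\lambda_i\rceil$ and $\Delta_i=\lceil\lambda_i^{3/2}\rceil$, so that $b_i=o(\Delta_i)$.

**The slope martingale.** Let $V_j=V_j^1+V_j^2+V_j^3+V_j^4$ be the sum of four independent martingales indexed by *levels* $j\ge D_1-1$, each started at $0$. In band $B_i$ they move as follows.

- $V^1$ moves only at the levels $D_i+2t\Delta_i$, $t\ge1$. After $t$ moves, its displacement in the band is $\pm2\Delta_im_iM_t$. Here $M$ is a fresh copy of the martingale of Lemma 2.5 with $N=D_i$. The sign is that of $V^1$ on entering the band, with $+$ at zero.
- $V^2$ moves only at the levels $D_i+(2t-1)\Delta_i$, $t\ge1$. Its displacement is $2\varepsilon\Delta_im_iM_t'$, for another copy $M'$.
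- $V^3$ makes one step, at level $D_i+\Delta_i$, uniform on $[-\varepsilon\beta_i,\varepsilon\beta_i]$.
- $V^4$ makes a step at every level $j$, uniform on $[-\alpha_j,\alpha_j]$.

Lemma 2.5(a) and the choice of signs give $|V^1|\le(1+3\varepsilon)\sum_i\beta_i+3\max_i\beta_i$. The other three components are $O(\varepsilon)$.

**The path.** Let $\Pi_{D_1}\subset\Pi_{D_1+1}\subset\cdots$ be Poisson processes on $(0,\infty)$ with intensities $\theta_j=e^{j-D_1}/n$, each obtained from the previous one by adding independent points. Their points are called *cuts*. The *cells* of level $j$ are the components of $[0,\infty)\setminus\Pi_j$. At level $D_1-1$ there is a single cell.

Give each cell of level $j$ an independent copy of the innovations that $V$ uses at level $j$. The cells containing a point $x$ then drive a copy $V_j(x)$ of $V$, with limit $V_\infty(x)$.

We add an independent *dither* $V^*(x)=\sum_{j\ge D_1}\alpha_jU_{j,\lfloor\theta_jx\rfloor}$, where the $U_{j,l}$ are independent and uniform on $[-1,1]$. Since $\frac49\Lambda<\frac12$, (2.5) shows that $|V_\infty|+|V^*|\le\frac12$ when $\varepsilon$ is small. Hence
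$$\pi_t=\Big\lfloor\int_0^t\big(\tfrac12+V_\infty(x)+V^*(x)\big)\,dx\Big\rfloor\tag{2.7}$$
is a path. Its law is our prior.

#### 2.2.3. Trees and their weights

We now define weights that bound the probability that two paths meet at given times.

For $d\in B_i$, let $t_1(d)$ and $t_2(d)$ count the moves that $V^1$ and $V^2$ make in $B_i$ up to level $d+b_i$. Call $d$ *regular* if $V^1$ does not move at any level in $[d,d+b_i]$. If $d$ is not regular, then $V^2$ does not move at any of these levels.

Put $B_0=\{D_1-1\}$. For $d'\le d$ with $d'\in B_{i'}$, $d\in B_i$ and $i\ge1$, define $c(d',d)$ by the following table. The weights $c_{s,t}$ and $c'_{s,t}$ belong to the martingales $M$ and $M'$ of band $i$. The constant $C_0=C_0(\varepsilon)$ is fixed in §3.3.

| Case | Condition | $c(d',d)$ |
|---|---|---|
| A | $i'=i$ and $d-d'\le3\Delta_i$ | $C_0/(m_i\sqrt{1+d-d'})$ |
| B | $i'=i$, $d-d'>3\Delta_i$, $d$ regular | $c_{t_1(d'),t_1(d)}/(2\Delta_im_i)$ |
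| C | $i'=i$, $d-d'>3\Delta_i$, $d$ not regular | $c'_{t_2(d'),t_2(d)}/(2\varepsilon\Delta_im_i)$ |
| D | $i'=i-1$ and $d\le D_i+\Delta_i$ | $C_0/(m_i\sqrt{1+d-D_i})$ |
| E | all other cases | $C_0\big(\sum_{i'<l\le i}\beta_l^2\big)^{-1/2}$ |

The weight $c(d',d)$ depends only on innovations of levels in $[D_i,d)$. It is deterministic if $i'<i$.

By a *tree* we mean a finite plane binary tree whose internal vertices carry integer labels $d\ge D_1$, nondecreasing away from the root. Give each internal vertex with label $d$ a copy of the innovations of levels below $d$. It inherits those of its parent and draws the missing ones independently. Set
$$\mathsf w(\mathcal T)=\mathbb E\prod c(d',d).$$
The product is over the internal vertices other than the root, where $d$ is the label of the vertex and $d'$ that of its parent. If the root has label $d$ and $d'$ lies in an earlier band, put $\mathsf w_{d'}(\mathcal T)=c(d',d)\,\mathsf w(\mathcal T)$. For the tree consisting of one leaf, put $\mathsf w_{d'}=1$.

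Integers $0=t_0<t_1<\dots<t_k<n$ define $k$ *gaps* $(t_{l-1},t_l)$. The *depth* of a gap is the first level at which it contains a cut. A sequence of depths $\mathbf d$ defines a tree $\mathcal T(\mathbf d)$. Its root is the leftmost gap of least depth, and its two subtrees are built in the same way from the gaps on either side. The labels are the depths, and the leaves correspond to $t_0,\dots,t_k$. The map $\mathbf d\mapsto\mathcal T(\mathbf d)$ is injective.

The next two statements are proved in §3.3 and §3.4.

**Proposition 2.6.** *Let $\pi,\pi'$ be copies of (2.7) that use the same cuts and are otherwise independent. For every $\mathbf d=(d_1,\dots,d_k)$,*
$$\sum_{0<t_1<\dots<t_k<n}\mathbb P\big(\text{the gaps have depths }\mathbf d,\ \ \pi_{t_l}=\pi'_{t_l}\text{ for all }l\big)\le(1+\varepsilon)^k\,\mathsf w_{D_1-1}(\mathcal T(\mathbf d)).$$

**Lemma 2.7.** *(a) Let $d\in B_i$ and $k\ge2$. The sum of $\mathsf w(\mathcal T)$ over trees with $k$ leaves, root label $d$ and all labels in $B_i$ is at most $Cs_i^{2-k}$.*

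*(b) Uniformly in $i'\ge0$ and $d'\in B_{i'}$, we have $\sum_{i>i'}s_i\sum_{d\in B_i}c(d',d)=o(1)$.*

#### 2.2.4. Proof of Proposition 2.4

**The truncation.** We forbid clusters of large likelihood ratios along the path. Let $q=\lceil3/\varepsilon\rceil$. Consider a subset of $\{1,\dots,n-1\}$ whose points carry types, and add the point $0$ with type $0$. Call this configuration *admissible* if, for each $i$, every cell of level $D_i-1$ contains
$$\text{at most one point of type}\le D_i/4,\quad\text{and at most $q$ points of type}\le D_i/(1+\varepsilon).\tag{2.8}$$
Admissibility is preserved when points are deleted or types are increased.

Let $\rho_t$ be the type of $X_{(t,\pi_t)}$. Let $\mathcal E$ be the event that $\rho_t\ge r$ for all $0\le t<n$ and that $(\rho_t)_{1\le t<n}$ is admissible. Define $Z$ as the mean, over the cuts and the path, of $\mathbf 1_{\mathcal E}\prod_{x\in\pi}\ell(X_x)$.

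**The first moment.** $\mathbb E_0Z$ is the probability of $\mathcal E$ when the observations on the path are independent with law $F_1$. For $2\le T\le n$, on the set $\{\ell\ge T\}$ we have $g\ge T/4$ and $F_1-F_0\ge F_1/2$. So (2.1) gives $F_1(\ell\ge T)\le8J_n/T$. Consequently, all the $\rho_t$ are at least $r$ with probability at least $(1-8e^rJ_n/n)^n$. Also $F_1(\rho\le x)\le Ce^x/n$ for all $x\ge0$.

Condition on all the $\rho_t$ being at least $r$. The types remain independent, and each is at most $x$ with a probability $p\le Ce^x/n$. Condition (2.8) is automatic if $D_i<r$. For $D_i\ge r$, the probability that some cell of level $D_i-1$ contains $k$ points of type at most $x$ is at most
$$(1+np)\,(p/\theta_{D_i-1})^{k-1}\le C^k\exp\{kx-(k-1)(D_i-1-D_1)\}.$$
For $(k,x)=(2,D_i/4)$ and for $(k,x)=(q+1,D_i/(1+\varepsilon))$, this is at most $e^{-D_i/3}$. Summing over $i$ gives the bound on $\mathbb E_0Z$ when $D_1$ is large.

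**The second moment.** By Jensen's inequality, we may let the two paths in $\mathbb E_0Z^2$ share their cuts. We keep the truncation only at their common nodes. Every other node then integrates to at most $1$. At the common nodes we use the inequality
$$\int\chi(\rho)\,\ell^2\,dF_0\le\chi(\infty)+\int\chi(\rho)(\ell-1)^2dF_0,$$
valid for nondecreasing $\chi\ge0$. It holds because $\chi(\rho)(2\ell-1)\le\chi(\log n)(2\ell-1)$ pointwise, and $\int(2\ell-1)\,dF_0\le1$.

Apply it to one common node at a time, treating a point of type $\infty$ as deleted. The node at time $0$ contributes a factor of at most $1+\kappa(\mathbb R)=1+o(1)$.

The leaves below a vertex with label in $B_i$ lie in one cell of level $D_i-1$. So call a tree with typed leaves admissible if the leaves below each such vertex satisfy (2.8). By Proposition 2.6,
$$\mathbb E_0Z^2\le(1+o(1))\sum_{\mathcal T}\mathsf w_{D_1-1}(\mathcal T)\int\mathbf 1\{\text{admissible}\}\prod\kappa(d\rho_l).\tag{2.9}$$
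Here the leftmost leaf has type $0$, and the types of the other leaves are integrated.

We bound this sum by induction on the height. Fix a level $d'$ and a type $\rho_*\ge0$. Consider trees of height at most $p$, with all labels in bands later than that of $d'$, and with one marked leaf of type $\rho_*$. Multiply $\mathsf w_{d'}(\mathcal T)$ by the $\kappa$-product measure of the admissible assignments of types $\ge\rho_*$ to the other leaves, and sum over these marked trees. Let $Q_p$ be the supremum of the result over $d'$ and $\rho_*$. Then $Q_0=1$, and the sum in (2.9) is at most $\sup_pQ_p$.

Suppose $Q_p\le1+\varepsilon$. Take a tree counted in $Q_{p+1}$, with root label $d\in B_i$. Its internal vertices with labels in $B_i$ form a top tree, from which $k\ge2$ subtrees hang. The weights within these $k+1$ trees depend on disjoint sets of innovations, so the weight factorizes.

One of the $k$ subtrees contains the marked leaf. In each of the others, mark a leaf of least type. These $k-1$ types are at least $\rho_*$. By (2.8), they all exceed $D_i/4$, and at most $q$ of them are at most $D_i/(1+\varepsilon)$. On this set of types, $\prod\vartheta(D_i/\rho_l)\ge(\varepsilon/16)^q$. By (2.4), the set has measure at most $C\,(s_i/(1+\varepsilon)^2)^{k-1}$. Lemma 2.7 now gives
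$$Q_{p+1}\le1+\sup_{d'}\sum_{i>i'}\sum_{d\in B_i}c(d',d)\sum_{k\ge2}Cs_i^{2-k}\,k\,(1+\varepsilon)^k\Big(\frac{s_i}{(1+\varepsilon)^2}\Big)^{k-1}=1+o(1),$$
uniformly in $p$. This closes the induction and proves $\mathbb E_0Z^2\le1+\delta$ for large $D_1$. ∎

### 2.3. The size of the risk

*Proof of Theorem 1.2.* Fix $\delta\in(0,1)$. We first claim that, for $1\le k\le n$, $k'\ge kn^\delta$ and large $n$,
$$J^{[k]}+\Lambda^{[k]}\le2n^{-\delta/2}J^{[k']}+\frac{\Lambda^{[k']}(\frac\delta2\log n)}{1+\delta/2},\qquad J^{[k]}\le o(1)\big(J^{[k']}+\Lambda^{[k']}\big).\tag{2.10}$$
The set $\{\ell>kn^{\delta/2}\}$ contributes nothing to $\Lambda^{[k]}$, and at most $2n^{-\delta/2}J^{[k']}$ to $J^{[k]}$. On its complement, let $\rho$ and $\rho'$ be the types for the lengths $k$ and $k'$. Then $\rho'\ge\max\{(1+\delta)\rho,\frac\delta2\log n\}$. Hence $\rho'\log\rho'$ tends to infinity uniformly, and it is at least $(1+\delta/2)(1+\mathbf 1_{\rho\ge1}\,\rho\log\rho)$. This proves (2.10).

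*Upper bound on the risk.* We show that $1+\log(1/\gamma_n)\ge n^{1-2\delta}/\xi_n$ for large $n$. We may assume $\xi_n<n^{1-2\delta}$. Let $k=\lceil\xi_nn^\delta\rceil$, and apply (2.10) to the lengths $\xi_n$ and $k$. It shows that the problem of length $k$ has $\underline\Lambda>9/8$ along any subsequence on which $J^{[k]}$ is bounded. By Theorem 1.1(a) and Lemma 2.1, there is a test on $\mathscr V_k^{(1)}$ with risk $\eta\to0$.

Let $N=\lfloor n/k\rfloor-1$. For $1\le i\le N$, cover the column $t=ik$ by segments of $2\lfloor k/2\rfloor+1$ of its nodes, disjoint except for the last two. Each segment is the first column of a translate of $\mathscr V_k^{(1)}$ inside $\mathscr V_n^{(a)}$. Run the test on every translate.

At most $C^N$ sequences of segments, one from each column, can be visited by a path. Reject if at least half of the tests reject along one such sequence. The tests along a sequence are independent, so the risk is at most $C^N\eta^{N/2}\le e^{-N}$.

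*Lower bound on the risk.* We show that $\log(1/\gamma_n)=O(n^{1+2\delta}/\xi_n)$. A single fixed path gives $\gamma_n\ge(1-\|F_0-F_1\|_{TV})^n$, which suffices if $\xi_n\le n^{2\delta}$.

Otherwise let $k=\lfloor\xi_nn^{-\delta}\rfloor$. By continuity, $J^{[\xi_n]}+\Lambda^{[\xi_n]}\le9/8$. So (2.10) gives $J^{[k]}\to0$ and $\limsup\Lambda^{[k]}<9/8$. Proposition 2.4 provides a prior on paths of length $k$ from the origin with $\mathbb E_0(1\wedge\mathcal L)\ge1/2$. There are $k$ possible endpoints. Conditioning on a suitable one leaves $\mathbb E_0(1\wedge\mathcal L)\ge1/(2k)$.

Join $\lceil n/k\rceil$ independent copies of the conditioned path by horizontal steps. The resulting likelihood ratio is a product of independent factors $\mathcal L_i$, and $1\wedge\prod\mathcal L_i\ge\prod(1\wedge\mathcal L_i)$. Discarding the observations after time $n-1$ cannot lower the risk. Thus $\gamma_n\ge(2k)^{-\lceil n/k\rceil}$. ∎

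*Proof of Corollary 1.3.* We describe the measure $(\ell-1)^2F_0$ in each case.

1. It has mass $(1+o(1))\mu_n^2$, of which $o(\mu_n^2)$ lies on $\{\ell>2\}$.
2. It has an atom of mass $(1+o(1))n^{-2\alpha}/p_n$, at which $\ell=n^{\alpha+o(1)}$. The remaining mass is $O(n^{-2\alpha})$.
3. It has density $\mu_n^2(\frac12-e^{-y/2})^2$ on $y>0$, and $\log(\ell(y)\vee1)=y/2+O(\log\log n)$.

In all cases $J_n\to0$. For $0<x\le1$, the quantity $\Lambda^{[n^x]}$ tends to $cx$, $c(x-\alpha)_+$ and $cx^2/4$ respectively. These functions equal $9/8$ at $x_c$, so Theorems 1.1 and 1.2 apply. ∎

## 3. Proof of the supporting results

### 3.1. Proof of Proposition 2.2

**The statistic.** Put $T=ne^{-r-2u_1}\ge1$. Let $g=(\ell-1)\mathbf 1_{\ell\le T}$ and $\zeta_x=(g(X_x)-\int g\,dF_0)/\sigma$. Then
$$\mathbb E\zeta_x=0,\ \ \mathbb E\zeta_x^2\le1\ \text{ off the path};\qquad\mathbb E\zeta_x=\sigma,\ \ \mathbb E\zeta_x^2\le4T\ \text{ on the path}.\tag{3.1}$$

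Let $k=\lceil(\log\lambda)^2\rceil$. For an integer $h\ge1$, let $u(h)$ be the least integer $u$ with $h\ge ne^{-r-u}$. Call $h$ *allowed* if $2^ku_0\le u(h)\le u_1$. Allowed values satisfy $Te^{u_1}\le h\le Le^{-u_0}$. For allowed $h$, set
$$q(h)=\frac4{9mu(h)h},\qquad K(h,y)=q(h)\,G\Big(\frac{y-vh}{mu(h)h}\Big),\qquad G(z)=\Big(1+\frac z2\Big)\mathbf 1_{[-2,1]}(z),$$
and set $q=K=0$ for other $h$. Define
$$S=\sum_{x_0,\dots,x_k\in\mathcal R}\ \prod_{j=1}^kK(x_j-x_{j-1})\ \prod_{j=0}^k\zeta_{x_j}.$$
We call the sequences $(x_0,\dots,x_k)$ with nonzero coefficient *chains*.

The allowed $h$ with $u(h)=u$ have total $q$-mass $(1+o(1))\,4/(9mu)$. Hence $R:=\sum_hq(h)$ satisfies
$$R=(1+o(1))\frac{4\lambda}{9m},\qquad\sigma^2R\ge1+\varepsilon,\qquad1\le R\le\lambda r^2 .$$
Put $A=\sigma^{k+1}R^kL$. The required event is $\{S>A/2\}$. By Chebyshev's inequality, it suffices to show that both variances of $S$ are $o(A^2)$ and that $\mathbb E_\pi S\ge(1-o(1))A$.

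**The null variance.** Since $\int G^2=9/4$, we have $\sum_yK(h,y)^2=q(h)(1+O(r^2e^{-u_1}))$. Distinct chains give orthogonal centered monomials. So $\mathbb E_0S=0$ and $\mathbb E_0S^2\le2|\mathcal R|R^k\le80mu_0L^2R^k$. The ratio of this bound to $A^2$ is at most $C\lambda^3(1+\varepsilon)^{-k}=o(1)$.

**The mean under $\mathbb P_\pi$.** Only chains contained in $\pi$ contribute, and all contributions are nonnegative. Draw their time increments $h_1,\dots,h_k$ independently from the law $q/R$. With probability $1-O(k^3/\lambda)$, any two of the numbers $u(h_j)$ differ by a factor of at least $2^k$. Fix such increments and list them as $h_{(1)}>\dots>h_{(k)}$. Put $u_{(j)}=u(h_{(j)})$ and $u_{(0)}=u_0$, so that $u_{(j)}\ge2^ku_{(j-1)}$.

The possible starting times of the chain form an interval $I'$ of length $(1-o(1))L$. Let $c_j$ be the time offset, within the chain, of the step of length $h_{(j)}$. By (2.2), for the chain starting at $t$, the value of $G$ on that step is
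$$G_j(t)=\Big(1+\frac{\nabla_j(t)}{2mu_{(j)}}\Big)_+\le\frac32,\qquad\nabla_j(t)=\frac{f(t+c_j+h_{(j)})-f(t+c_j)}{h_{(j)}}.$$
Let $P_j=G_1\cdots G_j$ and $P_0=1$. We must show that $\sum_{t\in I'}P_k(t)\ge(1-o(1))L$.

Fix $j$ and let $b=\lceil ne^{-r-2u_{(j-1)}}\rceil$. The ratios $h_{(j)}/b$, $b/L$ and $b/h_{(l)}$ for $l<j$ are all at most $2e^{-u_0}$. Divide $I'$ into windows $[s,s+b)$ and a last piece of between $1$ and $b$ points. Each $G_l$ is Lipschitz with constant $r^2/h_{(l)}$. So $P_{j-1}$ varies by at most $2k(3/2)^kr^2e^{-u_0}$ on a window.

The sum of $\nabla_j$ over a window is $f(s+b+c_j)-f(s+c_j)+O(h_{(j)})$. By (2.2), each of these increments of $f$ is at most $2mu_{(j-1)}b$. Their sum telescopes to at least $-4w$, because $\pi$ stays in $\mathcal R$. Their absolute values therefore add up to at most $36mu_{(j-1)}L$. Since $|\nabla_j|\le2$, we obtain
$$\Big|\sum_{t\in I'}P_{j-1}(t)\nabla_j(t)\Big|\le(3/2)^k\big(36mu_{(j-1)}+Ckr^2e^{-u_0}\big)L\le C(3/2)^kmu_{(j-1)}L.$$
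It follows that $\sum P_j\ge\sum P_{j-1}-C(3/4)^kL$. Summing over $j$ gives the required bound.

**The variance under $\mathbb P_\pi$.** Write $S=S'+S''$, where $S'$ collects the chains that avoid $\pi$. The null bound applies to $S'$.

For $S''$, disjoint chains give independent monomials. By (3.1), the covariance for two intersecting chains is at most
$$\prod_{x\text{ in exactly one chain}}\sigma\mathbf 1_\pi(x)\prod_{x\text{ in both chains}}\big(1+4T\mathbf 1_\pi(x)\big).$$
Each chain has diameter at most $b^*=4krLe^{-u_0}$. Two intersecting chains that meet $\pi$ thus lie in one of $O(L/b^*)$ squares of side $O(b^*)$.

Fix the square. Fix also the order in time of the nodes of the union, together with the chain or chains to which each node belongs. There are at most $3^{2k+3}$ such patterns. Extract a factor $(b^*)^2$, and give the first node of each chain the factor $\mathbf 1_{\text{square}}/b^*$. Give every other node the factor $K$ of the step ending at it. As a function of its node, each such factor $\chi$ satisfies
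$$\sum_{x\in\pi}\chi(x)\le r^3,\qquad\sum_x\chi(x)^2\le r^3,\qquad T\max_x\chi(x)\le r^3.$$
Sum over the nodes from the last to the first. A node in one chain contributes at most $\sigma r^3$, and a common node at most $r^3+4r^6$. Hence
$$\operatorname{Var}_\pi S''\le CLb^*(3r^7)^{2k+3}\le L^2e^{-u_0}r^{Ck}.$$
This is $o(A^2)$, since $A^2\ge\sigma^2L^2\ge r^{-3}L^2$ and $k\lambda=o(u_0)$. ∎

### 3.2. Proof of Lemma 2.5

**Construction.** Put $\eta=\varepsilon/(2\sqrt{\log N})$. The times $1,\dots,N$ are divided into *runs*. The age $\tau_t$ is the position of $t$ within its run, and $\tau_0=0$. At age $x$, the displacement due to the current run is $xY+W_x$, defined as follows.

- At age $x$, with probability $1/x$, the variable $Y$ is *renewed*: it is replaced by an independent sample from the density $\varphi$ of §1.1. In particular, it is renewed at the start of each run.
- $W_0=0$, and $W_x-W_{x-1}$ is an independent uniform variable on $[-\eta\sqrt x,\eta\sqrt x]$.

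The run ends at the first age $x$ with $|W_x|>\varepsilon x$. The next step begins a new run and includes an independent *kick*, uniform on $[-\varepsilon x,\varepsilon x]$. Let $M_t$ be the sum of the displacements of all runs, and of all kicks, up to time $t$.

The density $\varphi$ has mean zero, so $M$ is a martingale. We always have $|W_x|\le2\varepsilon x$. A run of length $x$ and its kick thus contribute between $-(2+3\varepsilon)x$ and $(1+3\varepsilon)x$. This proves (a).

Apply Kolmogorov's inequality on each dyadic range of ages. It shows that a new run ends by age $N$ with probability at most $\frac23(\eta/\varepsilon)^2(1+\log_2N)\le\frac12$. So, given $\mathcal F_s$, the expected number of runs starting in $(s,N]$ is at most $2$.

**The weights.** Let $u=t-s$. Let $\tau^*$ be the maximum of $\tau_s$ and the lengths of the runs that end at times in $[s,t)$. Set $c_{s,t}=(1+\varepsilon)\tilde c$, where
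$$\tilde c=\begin{cases}3\big/\big(\varepsilon\eta\sqrt{u(\tau_s+u)}\big)&\text{(i) if $Y$ is not renewed in }(s,t],\\ \varphi(Y)/\tau_t&\text{(ii) if it is renewed and }\tau_t>\tau^*,\\ 1/(2\varepsilon\tau^*)&\text{(iii) if it is renewed and }\tau_t\le\tau^*.\end{cases}$$
Here $Y$ is the value at time $t$.

**Proof of (b).** Condition on $\mathcal F_s$. In case (i), $M_t$ is a constant plus the sum of the next $u$ steps of $W$. That sum has variance at least $\eta^2u(\tau_s+u)/6$, so its density is at most $\varepsilon\tilde c$. Case (i) therefore contributes at most $\varepsilon\int\phi$ to the mean of $\phi(M_t)/\tilde c$.

Next condition also on all steps of $W$ and all renewal times. This determines the case and the ages. In case (ii), integrate over the current $Y$, which enters $M_t$ with coefficient $\tau_t$. In case (iii), a run of length $\tau^*$ ended in $[s,t)$, and we integrate over its kick. Either integration gives at most $\int\phi$. Adding case (i) proves (b).

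**Proof of (c).** Case (i) has conditional probability at most $\tau_s/(\tau_s+u)$. Its total contribution is at most
$$\frac C\eta\sum_{u\ge1}\frac{\tau_s}{\sqrt u\,(\tau_s+u)^{3/2}}\le C\sqrt{\log N}.$$
Case (iii) contributes at most $(1+\varepsilon)/(2\varepsilon)$ for each run starting after $s$. In case (ii), $\tau_t$ exceeds all ages seen during $[s,t)$, so each value $x>\tau_s$ occurs at most once. Given the steps of $W$ and the renewal times, the mean of $\varphi(Y)$ is $\int\varphi^2=4/9$. This gives the main term. ∎

### 3.3. Proof of Proposition 2.6

Fix the times and the cuts. For a gap $g$ of length $h$ and depth $d\in B_i$, write $c_g=c(d',d)$. Here $d'$ is the depth of its parent, or $D_1-1$ for the root. We evaluate $c_g$ on the innovations of the cells containing $g$. The joint law of these innovations is the one used to define $\mathsf w$, so
$$\mathbb E\prod_gc_g=\mathsf w_{D_1-1}(\mathcal T(\mathbf d)).$$

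**Step 1: the fine levels.** Let $K_0$ be a large integer, to be chosen depending only on $\varepsilon$. Let $\tilde V_g$ be the average over $g$ of
$$(V^1+V^2+V^3)_{d+b_i}+V^4_{d+K_0},$$
and let $\tilde V_g+e_g$ be the average of $V_\infty$ over $g$.

Call an innovation *private* to $g$ if its cell is contained in $g$ and its level exceeds the cutoff for its component in the last display. These families are disjoint for different gaps. They do not affect any $\tilde V_{g'}$ or $c_{g'}$, and those of $g$ do not affect $e_{g'}$ for $g'\ne g$.

Put $\delta_j^2=h^{-2}\sum_I|I\cap g|^2$, where the sum is over cells of level $j$. Given all non-private innovations, the $L^2$ norm of $e_g$ is at most
$$\nu_g=2\delta_{d+b_i}+2\sum_{j>d+K_0}\alpha_j\delta_j .$$
Indeed, the remaining change of $V^1+V^2+V^3$ is bounded by $1$. Its averages over the cells of level $d+b_i$ inside $g$ are conditionally independent and centered, and only two other cells of that level meet $g$. This gives the first term. The same argument, level by level, applies to $V^4$.

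Let $j(h)$ be the least $j$ with $\theta_jh\ge2$, so that $\theta_{j(h)}h<2e$. The closure of $g$ contains a full interval of the dither at level $j(h)$. Choose one such interval. Its variable affects no other gap. It adds to the average slope over $g$ a uniform variable on $[-\omega_g,\omega_g]$, where $\omega_g=\alpha_{j(h)}/(\theta_{j(h)}h)\ge\alpha_{j(h)}/6$.

By Chebyshev's inequality, the sum of this uniform variable and $e_g$ has conditional density at most
$$\Phi_g(x)=\frac1{2\omega_g}\min\Big\{1,\frac{\nu_g^2}{(|x|-\omega_g)_+^2}\Big\}.$$
With $\Gamma_g=1+2\nu_g/\omega_g+\alpha_d/(K_0\omega_g)$, we have
$$\int\Phi_g\le\Gamma_g,\qquad\sup\Phi_g\le K_0\Gamma_g/\alpha_d.\tag{3.2}$$

**Step 2: the coarse levels.** We claim that, for all real numbers $x_g$,
$$\mathbb E\prod_g\frac{\Phi_g(x_g-\tilde V_g)}{c_g}\le\prod_g\Gamma_g.\tag{3.3}$$
We remove the factors one at a time, children before parents.

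The gaps in the subtree of $g$ are consecutive. The gaps next to this stretch are ancestors of $g$, and so have depth at most $d'$. Hence a cell of level at least $d'$ that contains $g$ can meet only $g$, its descendants, and gaps of depth at most $d'$.

Once the descendants of $g$ have been removed, the following innovations of the cells containing $g$ thus occur in no remaining factor except that of $g$:

- those of $V^1,V^2,V^3$ at levels in $(d'+b_{i'},d)$;
- those of $V^4$ at levels in $(d'+K_0,d)$.

For the root we take $b_0=0$. We integrate over some of these innovations, holding all others fixed.

*Case B.* Since $d$ is regular, $V^1_{d+b_i}=V^1_{d-1}$ throughout $g$. Since $d-d'>3\Delta_i$, we have $t_1(d')<t_1(d)$. Integrate over the steps of $M$ between these two times. They enter $\tilde V_g$ only through the term $\pm2\Delta_im_iM_{t_1(d)}$. By Lemma 2.5(b), the result is at most $\int\Phi_g$.

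*Case C.* The same argument applies to $V^2$.

*Case A.* If $d-d'>2K_0+2$, at least $(d-d')/2$ steps of $V^4$ are available. Their sum has density at most $C/(m_i\sqrt{d-d'})$. If $d-d'\le2K_0+2$, use the second bound in (3.2).

*Case D.* Argue as in case A, with $D_i$ in place of $d'$.

*Case E.* The steps of $V^3$ in bands $i'+1,\dots,i-1$ are available. So is the step in band $i$ if $d>D_i+\Delta_i$. If that step is missing, then $i'\le i-2$, and $\beta_i\le C\beta_{i-1}$ by (2.6). In both situations the sum of the available steps has density at most $C(\sum_{i'<l\le i}\beta_l^2)^{-1/2}$.

If $C_0$ is large in terms of $\varepsilon$ and $K_0$, each case gives at most $\Gamma_g$. This proves (3.3).

**Step 3: the collision probability.** Weight the probability measure by $\prod_gc_g^{-1}$, and condition on the dither variables that were not chosen. By Steps 1 and 2, the average slopes over the gaps have joint density at most $\prod\Gamma_g$. Hence the integrals in (2.7) at the times $t_1,\dots,t_k$ have joint density at most $\prod\Gamma_g/h_g$, where $h_g$ is the length of $g$.

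The event $E_y=\{(\pi_{t_l})_l=y\}$ confines these integrals to a unit cube. By the Cauchy–Schwarz inequality, still given the cuts,
$$\sum_y\mathbb P(E_y)^2\le\sum_y\mathbb E\Big[\prod_gc_g^{-1};E_y\Big]\,\mathbb E\Big[\prod_gc_g;E_y\Big]\le\mathsf w_{D_1-1}(\mathcal T(\mathbf d))\prod_g\frac{\Gamma_g}{h_g}.$$

**Step 4: averaging over the cuts.** The depth of $g$ and the number $\Gamma_g$ depend only on $h$ and on the cuts inside $g$. They are therefore independent for different gaps. It remains to show that, for each $d$,
$$\sum_{h=1}^n\frac1h\,\mathbb E[\Gamma_g;\ \text{depth}=d]\le1+\varepsilon.\tag{3.4}$$

Let $x=\theta_dh$. The probability $p_h$ of depth $d$ is $e^{-x/e}-e^{-x}$ if $d>D_1$, and $1-e^{-h/n}$ if $d=D_1$. In the first case,
$$\sum_{h\ge1}\frac{p_h}h=\log\frac{1-e^{-\theta_d}}{1-e^{-\theta_d/e}}\le1.$$
In the second case, $\sum_{h\le n}p_h/h\le1$ directly. In both cases $p_h\le2xe^{-x/e}$.

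The number $\delta_{d+l}^2$ is the probability that two independent uniform points of $g$ lie in the same cell of level $d+l$. For $l\ge1$, the process $\Pi_{d+l}\setminus\Pi_d$ has intensity at least $\theta_{d+l}/2$. Thus
$$\mathbb E[\delta_{d+l}^2\mid\text{depth}=d]\le4e^{-l}/x.$$
Also $|j(h)-d|\le2+|\log x|$. By (2.6),
$$\mathbb E[\Gamma_g-1\mid\text{depth}=d]\le C(1+x^{-1/2})(1+|\log x|)^2\big(d^2e^{-b_i/2}+1/K_0\big),$$
where $C$ does not depend on $K_0$.

Multiply by $p_h/h$ and sum over $h$. The sum $\sum_hh^{-1}\min(x^{1/4},x^{-1})$ is bounded uniformly in $\theta_d$, so the result is at most $C(d^2e^{-b_i/2}+1/K_0)$. Taking first $K_0$ and then $D_1$ large proves (3.4). ∎

### 3.4. Proof of Lemma 2.7

(a) Let $\mathcal G_d$ be generated by the innovations of levels below $d$ for a single copy of $V$. For $d'\in B_i$, define $N_0(d')=1$ and
$$N_{p+1}(d')=1+s_i\sum_{d\in B_i,\ d\ge d'}\mathbb E\big[c(d',d)\,N_p(d)^2\,\big|\,\mathcal G_{d'}\big].\tag{3.5}$$
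The two subtrees of a vertex with label $d$ are independent given the innovations of levels below $d$. It follows that $\mathbb EN_p(d)^2$ increases, as $p\to\infty$, to $\sum_{\mathcal T}s_i^{k(\mathcal T)-2}\,\mathsf w(\mathcal T)$. The sum is over trees with root label $d$ and all labels in $B_i$, and $k(\mathcal T)$ is the number of leaves. So it suffices to bound $N_p$ by a constant.

Define $u$ on $\{0,\dots,D_i\}$ by
$$\frac1{u(\tau)}=\frac1{1+\varepsilon}-\frac1{(1+\varepsilon)^3\lambda_i}\sum_{\tau<x\le D_i}\frac1x .$$
For large $D_1$, the function $u$ is positive and decreasing, and $u(0)\le(1+\varepsilon)^2/\varepsilon$. We have $u(x-1)-u(x)\ge u(x)^2/((1+\varepsilon)^3\lambda_ix)$. Summing gives
$$\frac1{(1+\varepsilon)^3\lambda_i}\sum_{\tau<x\le D_i}\frac{u(x)^2}x\le u(\tau)-(1+\varepsilon).\tag{3.6}$$

We prove by induction on $p$ that $N_p(d)\le u(0)$ for all $d$, and that $N_p(d)\le u(\tau_{t_1(d)})$ for regular $d$. Both statements hold for $p=0$. For the inductive step, split the sum in (3.5) according to the cases in the table.

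Case A contributes at most $C\sqrt{\Delta_i}/\lambda_i=o(1)$.

In case C, each value of $t_2(d)$ arises from at most $b_i+1$ levels $d$. By Lemma 2.5(c), the contribution is at most $Cb_i/\Delta_i=o(1)$.

In case B, each value of $t_1(d)$ arises from at most $2\Delta_i$ levels. Condition on the first $t_1(d')$ steps of $M$, and put $\tau=\tau_{t_1(d')}$. By Lemma 2.5(c), (2.4) and (3.6), the contribution is at most
$$\frac{s_i}{m_i}\Big(\frac49(1+\varepsilon)\sum_{\tau<x\le D_i}\frac{u(x)^2}x+C\sqrt{\lambda_i}\Big)\le u(\tau)-(1+\varepsilon)+o(1).$$

For large $D_1$ we conclude that $N_{p+1}(d')\le\mathbb E[u(\tau_{t_1(d')})\mid\mathcal G_{d'}]$. This is always at most $u(0)$. If $d'$ is regular, then $\tau_{t_1(d')}$ is $\mathcal G_{d'}$-measurable, and the induction is complete.

(b) Case D occurs only for $i=i'+1$, and contributes at most $C\sqrt{\Delta_i}/\lambda_i=o(1)$.

For case E, put $S_i^2=\sum_{i'<l\le i}\beta_l^2$. By (2.5), $S_i\le1$ and $S_{i'+1}\ge1/(C\lambda_{i'+1}^2)$. Hence
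$$\sum_{i>i'}\frac{\beta_i^2}{S_i^2}\le1+\log\frac1{S_{i'+1}^2}\le C\log\lambda_{i'+1}.$$
Since $s_i|B_i|\le C\beta_i/\lambda_i$, the Cauchy–Schwarz inequality bounds the contribution of case E by
$$C\sum_{i>i'}\frac{\beta_i}{\lambda_iS_i}\le C\Big(\log\lambda_{i'+1}\sum_{i>i'}\lambda_i^{-2}\Big)^{1/2}\le C\Big(\frac{\log\lambda_{i'+1}}{\lambda_{i'+1}}\Big)^{1/2}=o(1).\qquad∎$$

## References

[1] E. Arias-Castro, E. J. Candès, H. Helgason and O. Zeitouni, *Searching for a trail of evidence in a maze*, Ann. Statist. **36** (2008), 1726–1757.

[2] E. Arias-Castro, D. L. Donoho and X. Huo, *Adaptive multiscale detection of filamentary structures in a background of uniform random points*, Ann. Statist. **34** (2006).

[3] I. Benjamini, R. Pemantle and Y. Peres, *Unpredictable paths and percolation*, Ann. Probab. **26** (1998).

[4] Q. Berger and H. Lacoin, *The high-temperature behavior for the directed polymer in dimension 1+2*, Ann. Inst. Henri Poincaré Probab. Stat. **53** (2017).

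[5] C. Butucea and Yu. I. Ingster, *Detection of a sparse submatrix of a high-dimensional noisy matrix*, Bernoulli **19** (2013).

[6] S. Chatterjee and O. Zeitouni, *Thresholds for detecting an anomalous path from noisy environments*, Ann. Appl. Probab. **28** (2018), 2635–2663.

[7] O. Häggström and E. Mossel, *Nearest-neighbor walks with low predictability profile and percolation in $2+\varepsilon$ dimensions*, Ann. Probab. **26** (1998).

[8] H. Lacoin, *New bounds for the free energy of directed polymers in dimension 1+1 and 1+2*, Comm. Math. Phys. **294** (2010).

[9] D. B. Madan and M. Yor, *Making Markov martingales meet marginals: with explicit constructions*, Bernoulli **8** (2002).

[10] D. Preiss, *Differentiability of Lipschitz functions on Banach spaces*, J. Funct. Anal. **91** (1990).
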